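\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BG}{\mathbb G}\nc{\BM}{\mathbb M}
\nc{\BP}{\mathbb P}\nc{\BQ}{\mathbb Q}\nc{\BR}{\mathbb R}\nc{\BT}{\mathbb T}
\nc{\BZ}{\mathbb Z}
\nc{\CA}{\mathcal A}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CK}{\mathcal K}
\nc{\CL}{\mathcal L}\nc{\CM}{\mathcal M}\nc{\CO}{\mathcal O}\nc{\CR}{\mathcal R}
\nc{\CU}{\mathcal U}\nc{\CV}{\mathcal V}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fz}{\mathfrak z}\nc{\fM}{\mathfrak M}
\nc{\sR}{\mathsf R}\nc{\bt}{\mathbf t}
\nc{\aff}{\mathrm{aff}}\nc{\gd}{\fg^\vee_{\aff}}
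\nc{\lam}{\lambda}\nc{\eps}{\epsilon}\nc{\linf}{\ell_\infty}
\nc{\Blam}{{\boldsymbol\lambda}}\nc{\Bmu}{{\boldsymbol\mu}}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Def}{Def}\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Convolution and fusion in all affine types]
{Convolution and fusion for the double affine Grassmannian:
the tensor equivalence in all affine types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman and Finkelberg proposed to realize convolution on the double affine
Grassmannian by Uhlenbeck spaces of partially resolved singularities of type $A$.
We show that this convolution, together with fusion, gives a symmetric monoidal
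equivalence with the integrable highest weight modules over the Langlands dual
algebra. This holds for every affine Kac--Moody algebra, twisted or not. Their
multiplicity conjecture is a numerical consequence of the untwisted simply connected
case. For all Kleinian singularities, including types $D$ and $E$, and all reductive
structure groups, we prove that the convolution morphism is semismall and decompose
the direct image of the intersection cohomology sheaf.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The finite-dimensional picture}
The geometric Satake equivalence for a reductive group \cite{MV} contains three
statements. First, the hyperbolic stalks of the sheaves $\IC^\lam$ on the affine
Grassmannian are the weight spaces of the irreducible modules over the dual group.
Second, convolution is semismall and decomposes with the tensor product
multiplicities. Third, the multiplicity spaces \emph{are} the spaces of intertwiners,
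compatibly with the associativity of convolution and with the commutativity that
comes from fusion.

For the untwisted affine group of a simply connected group, Braverman and Finkelberg
\cite{BF1,BF2} introduced finite-dimensional substitutes for the transversal slices
and for the convolution diagram. They conjectured the second statement
\cite[Conjecture~3.7]{BF2} and deduced it for $\SL(N)$ from the work of Nakajima
\cite{Na}; see \cite[Proposition~3.9]{BF2}. We prove all three statements for all
affine Lie algebras. We also prove the geometric half of the second one for an
arbitrary Kleinian singularity.

\subsection{The Lie algebra $\gd$}\label{SS:alg}
Let $G$ be a connected complex reductive group whose derived group $G'$ is almost
simple and simply connected. Let $\sigma$ be a pinned automorphism having the same
order $m\in\{1,2,3\}$ on $G$ and on $G'$, and assume that $(G/G')^\sigma$ is
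connected. The $\sigma$-fixed part $T$ of the maximal torus is then a torus; let
$\Lambda$ be its coweight lattice. Put $H=G\rtimes\langle\sigma\rangle$ and fix an
embedding $H\subset\GL(W)$. We extend the trace form of $W$ from $\Lambda$ to
$\Lambda_{\aff}=\BZ\times\Lambda\times\BQ$ by
\[
\big((k,\bar\lam,d),(k',\bar\lam',d')\big)=(\bar\lam,\bar\lam')+kd'+k'd .
\]
We call $k$ the level, and write $\delta=(0,0,1)$ and $|\lam|^2=(\lam,\lam)$.

The real roots of the loop algebra of $\fg$ twisted by $\sigma$ are the functions
$\check\alpha(k,\bar\lam,d)=\theta(\bar\lam)+jk$, where $\theta\ne0$ is a weight of $T$
in the $e^{2\pi ij/m}$-eigenspace of $\sigma$. The coroot $\alpha$ is defined by
$\check\alpha=2(\alpha,\cdot)/|\alpha|^2$. Let $\gd$ be the Kac--Moody algebra with
Cartan subalgebra $(\Lambda_{\aff}\otimes\BC)^*$, simple roots $\alpha_i$ and simple
coroots $\check\alpha_i$. We denote its Weyl group by $W_{\aff}$ and its irreducible
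highest weight modules by $L(\lam)$. Every affine Cartan matrix occurs in this way. If
$G=(G'\times T_{G'})/Z(G')$, with $T_{G'}$ the maximal torus of $G'$, then every
dominant integral weight of positive level occurs as well.

Let $\Gamma_K\subset\SL(2)$ be generated by
$\gamma=\operatorname{diag}(e^{-2\pi i/K},e^{2\pi i/K})$. A weight $\lam$ of level
$k>0$ defines a number and a homomorphism
\[
e(\lam)=|\lam|^2/2mk,\qquad
\lam:\Gamma_{mk}\to H,\quad\gamma\mapsto\sigma\exp(2\pi i\bar\lam/mk).
\]
The number and the conjugacy class of the homomorphism depend only on $W_{\aff}\lam$.
By the alcove description of twisted conjugacy classes (see \cite{Me}), the classes of
homomorphisms congruent to $\lam$ modulo $G'$ correspond to the dominant weights in
$\lam+\sum\BQ\alpha_i$, taken modulo $\BQ\delta$. Their centralizers in $G$ are
connected \cite{St}.

\subsection{Bundles on Kleinian stacks}
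For the moment let $\Gamma\subset\SL(2)$ be any finite subgroup and $H\subset\GL(W)$
any reductive group, possibly disconnected. Let $X$ be the canonical stacky resolution
of a crepant partial resolution of $\BA^2/\!/\Gamma$. The extreme cases are the minimal
resolution and the quotient stack $X_0=\BA^2/\Gamma$. We compactify $X$ by
$\linf=\BP^1/\Gamma$.

Fix $\mu:\Gamma\to H$. An $H$-bundle $F$ on $\bar X$ is \emph{framed} if it is
identified along $\linf$ with the flat bundle given by $\mu$. Its \emph{charge} is
$-\int\ch_2(F\times_HW)$. Let $\Bun^{\bt,c}_\mu(X)$ be the moduli space of framed
bundles of charge $c$ whose restriction to $X$ has topological type $\bt$. On $X_0$ a
topological type is a conjugacy class of homomorphisms $\nu:\Gamma\to H$.

As in \cite{BF2}, the Uhlenbeck space $\CU^{\bt,c}_\mu(X)$ is the closure of
$\Bun^{\bt,c}_\mu(X)$ in a quiver variety. Its points are framed bundles together with
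finitely many ``bubbles''. Let $\CU_\mu(X_0)$ be the union of these spaces for $X_0$,
with bubbles at the origin forgotten. It is a cone whose vertex $0$ is the flat bundle.
Restriction to the complement of the exceptional locus gives the projective
\emph{convolution morphism} $\varpi:\CU^{\bt,c}_\mu(X)\to\CU_\mu(X_0)$. Set
\[
M^{\bt,c}_\nu=H^0\big(\varpi^{-1}(0),\IC(\CU^{\bt,c}_\nu(X))\big).
\]
This is a representation of $\pi_0Z_H(\nu)$. The fibre of a bundle at the origin gives
a $Z_H(\nu)$-torsor on $\Bun^{\nu,c'}_\mu(X_0)$, and so $M^{\bt,c}_\nu$ defines a local
system $\CM^{\bt,c}_\nu$ there.

\begin{Thm}\label{T:A}
Let $\Gamma$, $H$ and $X$ be arbitrary.

\textup{(a)} The restriction of $\varpi$ to each stratum is semismall, and
$\varpi_*\IC$ is perverse.

\textup{(b)} There is a canonical isomorphism
\[
\varpi_*\IC(\CU^{\bt,c}_\mu(X))\simeq\bigoplus_{\nu,c'}
\IC\big(\Bun^{\nu,c'}_\mu(X_0),\CM^{\bt,c-c'}_\nu\big).
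\]

\textup{(c)} If $X$ is the minimal resolution, $M^{\bt,c}_\nu$ is the permutation
representation on the irreducible components of
$\varpi^{-1}(0)\cap\Bun^{\bt,c}_\nu(X)$ that have half the dimension of the ambient
manifold.
\end{Thm}

Thus the multiplicity spaces do not depend on $\mu$, and strata with bubbles away from
the origin do not contribute. The second fact is at variance with
\cite[Remark~3.8]{BF2}. Such strata do occur in the direct image from the Gieseker
space, but not in the direct image under $\varpi$. In types $D$ and $E$ we do not
obtain a representation-theoretic formula for $\dim M^{\bt,c}_\nu$.

\subsection{Convolution and fusion}\label{SS:conv}
We return to the group $H$ of \S\ref{SS:alg}. Let $\Blam=(\lam_1,\dots,\lam_n)$ be
dominant weights of levels $k_i>0$, and let $k=\sum k_i$. Let $S_{\vec k}$ be the mixed
Kleinian stack of \cite{BF2} over $\BA^2/\!/\Gamma_{mk}$ whose torus fixed points
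$s_1,\dots,s_n$ have stabilizers $\Gamma_{mk_i}$. For a weight
$\mu\in\sum\lam_i+\sum\BQ\alpha_i$, not necessarily dominant, let $\Bun^\Blam_\mu$
consist of the framed bundles on $\bar S_{\vec k}$ of type $\lam_i$ at $s_i$ and of
charge
\[
e(\lam_1)+\dots+e(\lam_n)-e(\mu).
\]
If $G\neq G'$, we also require that the bundle agree modulo $G'$ with the toric bundle
$F_\Blam$ of \S\ref{SS:fixed}. For all other $\mu$ the space is empty by definition.

We write $\CU^\Blam_\mu$ for the closure and $\IC^\Blam_\mu$ for its intersection
cohomology sheaf. For $n=1$ these are the slices. For $G=G'$ and $m=1$ they are the
spaces of \cite[3.1--3.4]{BF2}, up to a rescaling of $\delta$. As in \cite[2.9]{BF2},
the label $\mu$ is normalized so that $\varpi$ is an isomorphism over
$\Bun_\mu^{\lam_1+\dots+\lam_n}$.

Deforming $S_{\vec k}$ gives \emph{fusion isomorphisms}
$\varpi_*\IC^\Blam_\mu\simeq\varpi_*\IC^{w\Blam}_\mu$ for all permutations $w$
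(\S\ref{SS:fusion}). Let $\CV^\lam_\mu$ be the hyperbolic stalk of $\IC^\lam_\mu$ at the
vertex (\S\ref{SS:Phi}), and put $\CV^\lam=\bigoplus_\mu\CV^\lam_\mu$.

\begin{Thm}\label{T:B}
\textup{(a)} The graded space $\CV^\lam$ is a $\gd$-module isomorphic to $L(\lam)$.

\textup{(b)} There are canonical isomorphisms
\[
\varpi_*\IC^\Blam_\mu\simeq\bigoplus_{\nu\ \mathrm{dominant}}
\Hom_{\gd}(\CV^\nu,\CV^{\lam_1}\otimes\dots\otimes\CV^{\lam_n})\otimes\IC^\nu_\mu .
\]

\textup{(c)} Under these isomorphisms, factoring $\varpi$ through an intermediate stack
corresponds to composing intertwiners, and fusion corresponds to permuting the tensor
factors.

\textup{(d)} Let $n=2$. Up to scaling and adding a constant, the polarization of
$\CU^\Blam_\mu$ acts on the equivariant hyperbolic stalk of $\varpi_*\IC^\Blam_\mu$ by
$\xi\otimes1-\hbar r$. Here $\xi,\hbar$ are the equivariant parameters and $r$ is the
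standard classical $r$-matrix of $\gd$.
\end{Thm}

In other words, convolution and fusion make the semisimple category with simple objects
$\IC^\lam=(\IC^\lam_\mu)_\mu$ symmetric monoidal (without unit, as the levels are
positive). The functor $\CV$ is a symmetric monoidal equivalence onto the category of
direct sums of the modules $L(\lam)$. Conjecture~3.7 of \cite{BF2} follows from
Theorems~\ref{T:A}(a) and~\ref{T:B}(b) with $G=G'$ and $m=1$.

\subsection{Earlier work}
Nakajima \cite{Na} decomposed $\varpi_*\IC$ for vector bundles, and obtained the tensor
product multiplicities for $\SL(N)$ from level-rank duality. In affine type $A$ he later
constructed the module structure on hyperbolic stalks, compatibly with tensor products,
using bow varieties \cite{Na2}. That hyperbolic stalks and their deformations should
play this role is the content of \cite[Conjectures~3.25 and~3.27]{BFN}. Bouthier and
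Vasserot \cite{BV} work on the infinite-dimensional Grassmannian itself. They obtain an
equivalence of abelian categories in affine type and leave the monoidal structure
aside.

Several ideas below are borrowed. Proving semismallness by specialization was suggested
in \cite[3.12]{BF2}. Extracting a Lie algebra from the matrix coefficients of a
geometric $r$-matrix is the method of Maulik and Okounkov \cite{MO}. Danilenko
\cite{Da} found an operator of the form in Theorem~\ref{T:B}(d) for smooth convolution
varieties of finite type. Formula \eqref{E:c} is a geometric form of the equation of
\cite{ABRR}. We use neither level-rank duality nor the finite-dimensional Satake
equivalence.

\subsection{Contents}
Section~\ref{S:local} shows that an Uhlenbeck space is locally a product of slices.
Theorem~\ref{T:A} is deduced in Section~\ref{S:conv}. Section~\ref{S:fibre} makes $\CV$
a tensor functor, and Section~\ref{S:r} constructs $r$. In Section~\ref{S:Lie} we
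recover $\gd$ from $r$ and prove that $\CV^\lam$ is irreducible. Sheaves have complex
coefficients, and the $\IC$ sheaf of a reducible variety is the sum over its
components.

\section{Uhlenbeck spaces and their local models}\label{S:local}

In this section $\Gamma$ and $H$ are arbitrary, and $\fh=\Lie H$.

\subsection{Quiver description}\label{SS:quiver}
Let $\zeta$ be a rational stability parameter for the McKay quiver of $\Gamma$,
orthogonal to the dimension vector of the regular representation. Let $\fz$ be the
intersection of the complex root hyperplanes through $\zeta$. For $\tau\in\fz$, the
unframed quiver variety with this dimension vector, moment level $\tau$ and stability
$\zeta$ is a surface. Denote its stacky resolution by $X^\tau$, and put $X=X^0$. Every
$X$ of the Introduction comes from a dominant $\zeta$. We take $\zeta$ dominant except
when discussing fusion.

The \'etale slice description of quiver varieties \cite[\S2.7]{Na} gives the following.
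Near a stacky point $x$ the family is $\fz\times\BA^2/\Gamma_x$, because $\fz$ kills the
dimension vectors of the stable summands of the module attached to $x$. The
tautological bundles $\CR_j$ are there sums of tautological bundles for $\Gamma_x$. A
further partial resolution, with its tautological bundles, is locally the corresponding
one for $\Gamma_x$.

Let $\CE$ be a vector bundle on $\bar X^\tau$ which is flat on $\linf$. A section
vanishing on $\linf$ vanishes there to all orders. Since the canonical bundle is
$\CO(-3\linf)$, we get
\begin{equation}\label{E:van}
H^0(\CE(-l\linf))=H^2(\CE(-l\linf))=0\qquad(l=1,2).
\end{equation}
A \emph{perverse coherent sheaf} will mean a perfect complex of amplitude $[-1,1]$ which
is a vector bundle outside a finite subset of $X^\tau$. ADHM data on $\Gamma$-modules
$(V,W)$ define a three-term complex of tautological bundles, their \emph{monad}
\cite{NaM}.

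\begin{Prop}\label{P:ADHM}
The monad identifies the stack of $\zeta$-semistable ADHM data with moment level in
$\fz$ with the stack of framed perverse coherent sheaves on the surfaces $\bar X^\tau$.
One has $V_j=H^1(E\otimes\CR_j(-\linf))$.
\end{Prop}

\begin{proof}
For cyclic $\Gamma$ this is \cite[Proposition~2.4, Lemma~2.12]{BF2}. We explain why
$\Gamma$ plays no role. The resolution of the diagonal in \cite[\S3]{NaM} is
constructed on the minimal resolution for all $\Gamma$, and the McKay equivalence
\cite{KV} carries it to $\bar X^\tau$. As in \cite[\S5]{NaM}, it identifies ADHM data over
any base with the framed complexes $E$ for which
$R\Gamma(E\otimes\CR_j(-l\linf))$, $l=1,2$, is fibrewise concentrated in degree $1$.
Perverse coherent sheaves have this property, by the proof of \eqref{E:van}.

It remains to see that a monad is perverse exactly when $V$ is semistable. The outer
cohomology groups of its fibre at $x$ are $\Hom(P_x,V)$ and $\Hom(V,P_x)^*$, where $P_x$
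is the polystable module attached to $x$. Suppose that $V$ is semistable and $x$ is not
stacky. Then these groups vanish unless $P_x$ is one of the finitely many stable
factors of $V$.

If $V$ is unstable, we may assume by duality that it has a destabilizing unframed
submodule. Take a minimal one, $V'$. Then $\Hom(V',P_x)=0$ for all $x$, so the monad of
$V'$ reduces to a map between two bundles of equal rank. This map is not an
isomorphism, as $V'$ can be recovered from it. So it degenerates along a curve, and
$\Hom(P_x,V)\ne0$ on that curve.
\end{proof}

An \emph{$H$-structure} on a family $E$ of framed perverse coherent sheaves is a
reduction to $H$ over the locus $U$ where $E$ is a vector bundle, equal to the standard
reduction on $\linf$.

\begin{Lem}
Perverse coherent sheaves with $H$-structure form a closed substack.
\end{Lem}

\begin{proof}
Let $S$ be the base of $E$, and let $\CE$ be the bundle on $U$ attached to a
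representation of $\GL(W)$. Extend $\CE^*$ to a coherent sheaf $Q$ on the whole family.
For any $S'\to S$ we have $H^0(U_{S'},\CE)=\Hom(Q_{S'},\CO)$, since the complement of $U$
has fibrewise codimension two. This functor is represented by a linear scheme over $S$.
Restriction to $\linf$ is injective on its fibres by \eqref{E:van}, hence is a closed
embedding. Now realize the affine variety $\GL(W)/H$ as a closed orbit in a
representation.
\end{proof}

\subsection{Uhlenbeck spaces}
Let $\fM_\mu(X;V)$ be the reduced GIT quotient of this substack at $\tau=0$. Its points
are the polystable objects
\begin{equation}\label{E:point}
E=F\oplus\bigoplus_{x\in Z}R_x[-1].
\end{equation}
Here $F$ is a framed $H$-bundle, $Z$ is finite, and the bubble $R_x$ is a representation
of $\Gamma_x$ placed at $x$. We always include the stacky points in $Z$, allowing
$R_x=0$. The charge of $E$ is that of $F$ plus $\sum\dim R_x/|\Gamma_x|$.

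By Riemann--Roch, $(\bt,c)$ determines $V$, and $\CU^{\bt,c}_\mu(X)$ is the closure of
$\Bun^{\bt,c}_\mu(X)$ in $\fM_\mu(X;V)$. A \emph{stratum} is a connected component of a
locus on which the $R_x$ at the stacky points and the multiplicities of the other
bubbles are constant. Adding fixed bubbles at stacky points is a finite injective
morphism, and we identify sheaves with their direct images under it.

The space of bundles is smooth by \eqref{E:van}, with tangent space
$H^1(\fh_F(-\linf))$. For $\GL(W)$ its symplectic form is the Serre duality pairing. For
$H$ it is a symplectic submanifold, because $\mathfrak{gl}(W)=\fh\oplus\fh^\perp$.

\subsection{Charts}
Given $\nu_x:\Gamma_x\to H$, let $\BM_x=\BM(\nu_x,R_x)$ be the scheme of
$\Gamma_x$-equivariant ADHM data on $(R_x,W)$ whose monad on $\BP^2/\Gamma_x$ has an
$H$-structure. It is a cone.

Let $E$ be as in \eqref{E:point}, over any $\tau\in\fz$, and put
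$\GL_R=\prod\GL(R_x)^{\Gamma_x}$. Choose local coordinates at each $x\in Z$ and an
identification of $F_x$ with some $\nu_x$. A \emph{chart} at $E$ consists of:
\begin{itemize}
\item a Luna slice $(S,s)$ at $E$ for the stack of sheaves with $H$-structure;
\item a strongly \'etale $\GL_R$-equivariant map over $\fz$
\[
f:S\to\fz\times N\times\prod_{x\in Z}\BM_x,\qquad f(s)=(\tau,0),
\]
where $N$ is a vector space with trivial action;
\item for each $x$, an equivariant isomorphism $\psi_x$, on an \'etale neighbourhood of
$(s,x)$, between the universal complex and the monad pulled back from $\BM_x$. It must
preserve $H$-structures and extend the given identification.
\end{itemize}

\begin{Prop}\label{P:chart}
Charts exist, with $N=H^1(\fh_F(-\linf))$. Given a torus of symmetries fixing $E$, they
can be chosen equivariant for a finite cover of it.
\end{Prop}

\begin{proof}
Let $E_x$ be the restriction of $E$ to the formal neighbourhood of $x$. Let $\Def_x$ be
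the functor, on Artinian rings, of deformations of $E_x$ with an $H$-structure on the
punctured neighbourhood.

We claim that $\widehat S\to\widehat\fz\times\prod\Def_x$ is smooth. Consider a small
extension, a global deformation, and lifts of its germs. Put
$U=\bar X^\tau\setminus Z$. By \eqref{E:van} we have $H^2(U,\fh_F(-\linf))=0$, and
$H^1(U,\fh_F(-\linf))\to H^2_Z(\fh_F)$ is onto. The first fact shows that the framed
$H$-bundle on $U$ lifts. The second allows us to make the lift agree with the given
ones on the punctured neighbourhoods. Formal gluing of perfect complexes \cite{Bh}
proves the claim.

Applied to $\BP^2/\Gamma_x$ and the flat bundle, the claim says that
$\widehat\BM_x\to\Def_x$ is smooth. This map is also injective on tangent spaces, since
\[
\Ext^1(E_x,E_x)=\Hom_{\Gamma_x}(R_x,R_x\otimes\BC^2)\oplus
\Hom_{\Gamma_x}(W,R_x)\oplus\Hom_{\Gamma_x}(R_x,W)
\]
is the ambient space of $\BM_x$. So $\widehat\BM_x$ is a hull of $\Def_x$. We can
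therefore lift $\widehat S\to\Def_x$ to $\widehat\BM_x$ order by order, together with
$\psi_x$. At each order the choices form an affine space on which the reductive
stabilizer of $E$ acts, so they can be made equivariantly. The resulting map
$\widehat S\to\widehat\fz\times\prod\widehat\BM_x$ is smooth. Its relative tangent space
is the space $H^1(\fh_F(-\linf))$ of locally trivial deformations. Adding coordinates
along the fibre gives a formal chart.

To algebraize it, represent the complexes by minimal ones, so that $\psi_x$ is a triple
of matrices. Write $f$ and $\psi_x$ as finite combinations of covariants of the
stabilizer (and of $\Gamma_x$). The coefficients are formal series in the invariants of
$S$, respectively of $S\times\BA^2$, and all our conditions are polynomial equations on
them. Popescu's nested approximation theorem \cite{Po} states that a formal solution of
such a system, in which the unknowns depend on nested sets of variables, can be
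approximated to any order by algebraic power series with the same dependence. The
approximating $f$ is \'etale at $s$. It is strongly \'etale near $s$ by Luna's
fundamental lemma.
\end{proof}

A chart identifies the stalks of the sheaves considered below with those of their local
models. A torus equivariant chart does the same for hyperbolic stalks.

\begin{Lem}\label{L:can}
These identifications depend only on the connected components of the chosen
isomorphisms $F_x\simeq\nu_x$. They are compatible with passing to nearby points and
with adding bubbles at stacky points.
\end{Lem}

\begin{proof}
We work over a fixed $\tau$. The differential of $S\to\BM_x$ at $s$ is the restriction
map to $\Ext^1(E_x,E_x)$. So two charts with the same initial choices differ by a germ
$g$ of an automorphism of the cone $N\times\prod\BM_x$ whose differential is the
identity modulo $N$. The germs $t^{-1}g(t\,\cdot)$, $0\le t\le1$, followed by a path of
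linear maps, join $g$ to the identity. They are equivariant, and they preserve the loci
that define our sheaves, these being preimages of cones in $\prod\BM_x$. Hence $g$ acts
trivially on stalks and hyperbolic stalks.

Other initial choices change the differential by elements of $Z_H(\nu_x)$ and of the
connected group $\GL(2)^{\Gamma_x}$. The same scaling deforms the map that adds bubbles
into the standard inclusion of cones. Finally, because of the $\psi_x$, a chart followed
by charts of the local models at a nearby point is again a chart.
\end{proof}

\section{The convolution morphism}\label{S:conv}

\subsection{Locality}\label{SS:loc}
Let $\zeta'$ lie in the closure of the face of $\zeta$, and let $X'$ be the corresponding
stack. Every $\zeta$-semistable datum is $\zeta'$-semistable, and its two monads $E$ and
$E'$ agree away from the contracted curves. This gives a projective morphism
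$\varpi:\fM_\mu(X;V)\to\fM_\mu(X';V)$.

By \S\ref{SS:quiver}, the complex $E$ near the curves over $x\in X'$ is obtained from the
germ of $E'$ at $x$ by the same rule as in the local model: one replaces the
tautological bundles of $X'$ by those of $X$. By Proposition~\ref{P:ADHM},
$\zeta$-semistability means that $E$ is perverse. So semistability, the existence of an
$H$-structure, local freeness, and the topological type near these curves can all be
read from the germs of $E'$. It follows that in a chart of the target
\begin{equation}\label{E:prod}
\varpi=\operatorname{id}_N\times\prod_{x\in Z}\varpi_x .
\end{equation}
Here $\varpi_x$ is the convolution morphism for $\Gamma_x$ with framing $\nu_x$. It is the
identity if no curve lies over $x$. A chart of the target followed by charts of the
sources of the $\varpi_x$ is a chart of the source.

The difference between the charges of $E$ and $E'$ is a sum of terms depending only on
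these germs. Hence the charge of $E$ is the charge of the bundle $F$ at the centre of
the chart plus the charges in the local models.

\subsection{Proof of Theorem~\ref{T:A}}
(a) Let $j:S\to\fM_\mu(X;V)$ be a stratum. By Proposition~\ref{P:chart}, the family over
$\fz$ is \'etale locally trivial, together with its strata and their closures. So
$j_!\BC[\dim S]$ and $\IC$ are the nearby cycles, along a general line in $\fz$, of the
corresponding sheaves on the general fibres.

At moment level $\tau$, the dimension vector of an unframed submodule or quotient is
killed by $\tau$. For general $\tau$ it is therefore killed by $\zeta$, and the GIT
quotient equals the affine quotient. Nearby cycles are $t$-exact and commute with proper
direct images. Thus $\varpi_*\IC$ is perverse, and
$\varpi_!j_!\BC[\dim S]\in{}^pD^{\le0}$. The latter says that $\varpi|_S$ is semismall.

(b) The direct image is semisimple by the decomposition theorem. Take a chart at a
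general point of the support of a simple summand. By \eqref{E:prod}, the direct image is
there an external product in which each bubble $x\ne0$ contributes the $\IC$ sheaf of an
Uhlenbeck space of $\BA^2$. Every summand has full support along a component of that
factor, so the bubble disappears at nearby points of the support. As our point is
general, it has no bubbles outside the origin.

Each summand is therefore the $\IC$ sheaf of a local system on a component of some
$\Bun^{\nu,c'}_\mu(X_0)$. The sum of these local systems is the cohomology sheaf of
$\varpi_*\IC$ on that stratum in degree $-\dim N$. By \S\ref{SS:loc}, a chart identifies
its stalk at $F$ with $M^{\bt,c-c'}_\nu$. By Lemma~\ref{L:can}, this identification
depends only on an isomorphism $F_0\simeq\nu$, and is locally constant in $F$ and in
that isomorphism. So the local system is $\CM^{\bt,c-c'}_\nu$.

(c) The stalks of the $\IC$ sheaves of Uhlenbeck spaces of $\BA^2$ lie in even degrees
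\cite[\S7]{BFG}. This is proved there for simple simply connected groups. It follows for
$H$, whose Uhlenbeck spaces are finite birational images of unions of products of
those. By Proposition~\ref{P:chart} the same holds on the minimal resolution. On a
boundary stratum $S$ the stalks thus lie in degrees $\le-\dim S-2$, while
$2\dim(S\cap\varpi^{-1}(0))\le\dim S$ by (a). So the boundary contributes only in degrees
$\le-2$, and $M^{\bt,c}_\nu$ is the compactly supported cohomology of
$\varpi^{-1}(0)\cap\Bun$ in degree $\dim\Bun$. \qed

\subsection{The cyclic case}
From now on we are in the setting of \S\ref{SS:conv}. The group $Z_H(\nu)$ is generated by
a connected group and $\nu(\Gamma)$, and so is its subgroup centralizing $T$. On the
moduli spaces, $\nu(\Gamma)$ acts in the same way as the subgroup $\Gamma$ of the connected
group $\BG_m^2$ of rotations. Hence the identifications of Lemma~\ref{L:can} involve no
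choices, and the local systems are trivial. We obtain canonical isomorphisms
\begin{equation}\label{E:dec}
\varpi_*\IC^\Blam_\mu=\bigoplus_\nu M^\Blam_\nu\otimes\IC^\nu_\mu,\qquad
\varpi'_*\IC_\mu^{\lam_1,\lam_2,\lam_3}=
\bigoplus_\nu M^{\lam_1,\lam_2}_\nu\otimes\IC^{\nu,\lam_3}_\mu .
\end{equation}
Here $\nu$ is dominant and $\varpi'$ contracts the first curve. The second formula follows
from \eqref{E:prod} exactly as the first does, and it has an analogue for every grouping
of consecutive factors.

\subsection{Fusion}\label{SS:fusion}
For $X=S_{\vec k}$ and general $\tau$, the coarse space of $X^\tau$ is the affine surface
$uv=\prod(z-z_i)^{mk_i}$. Let $\zeta$ run over the chambers of the real part of $\fz$. The
general fibre does not change, while the central fibres are the stacks $S_{w\vec k}$ for
all orderings $w$. The morphism $\varpi$ does not depend on the quiver presentation of
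$S_{w\vec k}$, since it is described on points by restriction.

The direct image of the $\IC$ sheaf of the total family to the affine quotient is locally
acyclic over $\fz$. So each of its summands dominates $\fz$. By the decomposition theorem
it is the $\IC$ sheaf of the closure of the general fibres, whatever the chamber.
Restricting to $\tau=0$ defines the fusion isomorphisms. By construction they commute
with the canonical morphisms from the shifted constant sheaf.

\section{The fibre functor}\label{S:fibre}

Fix a rational vector $\rho$ with $(\rho,\alpha_i)=1$ for all $i$, and put
$\hgt=(\rho,\cdot)$.

\begin{Lem}\label{L:wt}
\textup{(a)} If $\Bun^\lam_\mu\ne\emptyset$, then $|\mu|^2\le|\lam|^2$. Equality holds only
for $\mu\in W_{\aff}\lam$, and then the space is a point.

\textup{(b)} If moreover $\mu$ is dominant, then $\dim\Bun^\lam_\mu=2\hgt(\lam-\mu)$.

\textup{(c)} If $\mu$ and $\mu+\alpha_i$ are dominant, then
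$\Bun^{\mu+\alpha_i}_\mu\neq\emptyset$.
\end{Lem}

\begin{proof}
(a) We have $2\dim V=|\lam|^2-|\mu|^2$, and $V=0$ only for the flat bundle.

(b) Put $K=mk$. For $t\in\BZ/K$, let $v_t$ be the multiplicity of the $t$-th character of
$\Gamma$ in the ADHM space of the adjoint bundle. Let $w_t(\lam)$ be its multiplicity in
$\fg$, with $\Gamma$ acting through $\lam$. The required dimension is $v_0$. The fibre of
the monad at the origin gives
\[
2v_t-v_{t-1}-v_{t+1}=w_t(\mu)-w_t(\lam).
\]
Also $2\sum v_t=\kappa(|\lam|^2-|\mu|^2)$, where $\kappa$ is the ratio of the Killing form
to the trace form on $\Lie G'$. Let $b$ be the $K$-periodic function equal to $t(K-t)$ on
$[0,K]$. Summing the equations against $b$ gives $v_0=f(\lam)-f(\mu)$, where
\[
2Kf(\lam)=\kappa|\lam|^2+\sum b\big(\theta(\bar\lam)+jk\big).
\]
The sum is over the joint weights $(\theta,j\bmod m)$ of $T$ and $\sigma$ in $\fg$.

On $\lam+\sum\BR\alpha_i$ the function $f$ is $W_{\aff}$-invariant. It is affine on each
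chamber, since the quadratic terms cancel. Moreover $f-|\check\alpha_i|$ is smooth across
the $i$-th wall. So the affine function $f_0$ that equals $f$ on the dominant chamber
satisfies $f_0(x-\check\alpha_i(x)\alpha_i)=f_0(x)-2\check\alpha_i(x)$. Its linear part
therefore takes the value $2$ on each $\alpha_i$.

(c) Put $l=\check\alpha_i(\mu)$. Serre's construction gives a framed $\SL(2)$-bundle on
$\BP^2$ which is an extension of the ideal $(x^{l+1},y)$ by $\CO$. A lift of $\gamma$ acts
with eigenvalues $e^{\pm\pi il/K}$ on the framing and $e^{\pm\pi i(l+2)/K}$ at the origin.
Induce this bundle along the root homomorphism $\SL(2)\to G$ of $\check\alpha_i$. We have
$\mu(\gamma)=z\,\bar\alpha_i(e^{\pi il/K})$, where $z\in H$ centralizes this $\SL(2)$.
Multiplying the lift by $z$ gives an equivariant $H$-bundle of type $\mu$ at infinity and
$\mu+\alpha_i$ at the origin. Its charge is
$(l+1)|\alpha_i|^2/2K=e(\mu+\alpha_i)-e(\mu)$.
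\end{proof}

The spaces $\Bun^\lam_\mu$ are symplectic and depend only on $W_{\aff}\mu$. Their closures
are cones, of positive dimension unless $V=0$. Consequently \emph{$\hgt(\lam-\mu)$ is a
positive integer whenever $\mu\ne\lam$ and $\Bun^\lam_\mu\neq\emptyset$.}

\subsection{Fixed points}\label{SS:fixed}
The torus $\BT=\BG_m^2\times T$ acts by rotations and by changes of framing. Let
$(\eps_1,\eps_2,a)$ be the coordinates on $\Lie\BT$, and let $\sR=\BC[\Lie\BT]$. We shall also
use the coordinates
\[
\hbar=\eps_1+\eps_2,\qquad\xi=a+\tfrac12(\eps_1-\eps_2)\mu\pmod\delta .
\]
The subtorus $A=\{\hbar=0\}$ preserves the symplectic forms and acts trivially on $\fz$.

By the toric description of line bundles, the framed $T\times\langle\sigma\rangle$-bundles
$F_\Bmu$ correspond to the decompositions $\bar\mu=\bar\mu_1+\dots+\bar\mu_n$ in $\Lambda$.
The bundle $F_\Bmu$ has type $(k_i,\bar\mu_i)$ at $s_i$. The tangent weights
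$\eps^i_1,\eps^i_2$ at $s_i$ and the weight $a^i$ of the fibre are given by
\begin{equation}\label{E:wts}
\eps_1^i+\eps_2^i=\hbar,\qquad
k_i\eps^i_2=k\eps_2-\hbar\sum_{l<i}k_l,\qquad
a^i-\eps_2^i\bar\mu_i=a-\eps_2\bar\mu+\hbar\sum_{l<i}\bar\mu_l .
\end{equation}
So each local model has the same $\hbar$, and the same $\xi$ modulo $\hbar$.

Consider the one-parameter subgroup of $A$ in the direction $\xi=\rho$; we denote it by
$\rho$ as well. It contains an element that acts trivially on the surface and changes the
framing by $\sigma\exp(2\pi i\bar\rho/mh)$, where $h$ is the level of $\rho$. The
centralizer of this element of $H$ is $T\times\langle\sigma\rangle$, because $\rho$ lies on
no wall. A fixed bundle has an automorphism with this value at infinity, so it reduces to
the centralizer. Thus $\rho$ and $A$ have the same fixed points, namely the objects
$F_\Bmu\oplus\bigoplus R_i[-1]$ with $R_i$ at $s_i$. The same holds for every $\tau$.

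At such a point, $\CU^\Blam_\mu$ has the local model $N\times\prod\CU^{\lam_i}_{\mu_i}$, where
the lift $\mu_i$ of $\bar\mu_i$ is defined by $2\dim R_i=|\lam_i|^2-|\mu_i|^2$. Conversely
$\lam_i$ and $\mu_i$ determine $R_i$. By localization and \eqref{E:wts}, the charge of
$F_\Bmu$ is $\sum|\bar\mu_i|^2/2mk_i-|\bar\mu|^2/2mk$. The condition on the total charge then
reads $\sum\mu_i=\mu$. So the fixed points of $\CU^\Blam_\mu$ are the tuples
$p=(\mu_1,\dots,\mu_n)$ with sum $\mu$ and with all $\CU^{\lam_i}_{\mu_i}$ nonempty.

\subsection{Hyperbolic stalks}\label{SS:Phi}
For a fixed point $p$ let $\CA_p$ be its attracting set under $\rho$, and put
$\Phi_p(\CK)=H^*_{\CA_p}(\CK)$. For the vertex we write $\Phi$, and we set
$\CV^\lam_\mu=\Phi(\IC^\lam_\mu)$. Let $v_\lam$ be the canonical generator of
$\CV^\lam_\lam=\BC$.

We shall use the following standard fact. If $\BG_m$ contracts a variety $O$ onto a
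projective subvariety $Y$, then $H^*(O,\IC)=H^*(Y,\IC)$ is pure, and hence equivariantly
formal.

\begin{Lem}\label{L:Phi}
The space $\CV^\lam_\mu$ is concentrated in degree $0$, and $\Phi$ kills no simple summand of
$\IC^\lam_\mu$. Canonically,
$\Phi_p(\IC^\Blam_\mu)=\CV^{\lam_1}_{\mu_1}\otimes\dots\otimes\CV^{\lam_n}_{\mu_n}$.
\end{Lem}

\begin{proof}
Apply the Hilbert--Mumford criterion to $\GL(V)^\Gamma\times\BG_m$. It shows that the ADHM
data attracted to the vertex are conjugate into finitely many linear subspaces, each
spanned by the positive weight spaces of a symplectic one-parameter subgroup. So the
attracting set in any space of bundles on $X_0$ is isotropic. Attracted bubbles lie on a
coordinate axis. Hence the attracting set has at most half the dimension in each stratum,
and so does the repelling set $\CA^-$.

By Braden's theorem \cite{Br}, $\Phi(\IC)=H_c^*(\CA^-,\IC)$. This lies in degrees $\le0$, and
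by duality also in degrees $\geq0$. The stalk of a simple summand at the vertex is nonzero
and equivariantly formal, so its hyperbolic stalk is nonzero by the localization theorem.
The last assertion follows from Lemma~\ref{L:can}. The factor $N$ is symplectic and has no
zero weight, so it contributes the fundamental class of its attracting subspace, in
degree $0$.
\end{proof}

\subsection{The tensor structure}
By Lemma~\ref{L:Phi}, equivariant hyperbolic stalks are obtained from the ordinary ones by
tensoring with $\sR$. Localize $H^*_\BT(\CU^\Blam_\mu,\IC)$ at the prime ideal $(\hbar)$. The
localization theorem, applied on the target and on the source of $\varpi$, computes it in
two ways. We get an isomorphism
\[
J:\Phi(\varpi_*\IC^\Blam_\mu)\otimes\sR_{(\hbar)}\longrightarrow
(\CV^{\lam_1}\otimes\dots\otimes\CV^{\lam_n})_\mu\otimes\sR_{(\hbar)} .
\]
It depends only on the $\BT$-variety $\CU^\Blam_\mu$ and its charts. Write
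\[
J=\big(1+\hbar j(\xi)+O(\hbar^2)\big)J_0 .
\]
Subscripts on $j$ list the tensor factors in the order in which they are convolved. The
operator $j_{12,3}$ is $\bigoplus_\nu1\otimes j^{\nu,\lam_3}$, formed with respect to the
decomposition
$J_0:\bigoplus_\nu M_\nu^{\lam_1,\lam_2}\otimes\CV^\nu\simeq\CV^{\lam_1}\otimes\CV^{\lam_2}$.
Other groupings are read in the same way.

\begin{Prop}\label{P:J}
\textup{(a)} $J_0$ does not depend on $\xi$. It takes the fusion isomorphisms to the
permutations of the tensor factors.

\textup{(b)} $J_0$ is compatible with the factorizations of $\varpi$, and
$j_{1,2,3}=j_{12,3}+j_{1,2}=j_{1,23}+j_{2,3}$.

\textup{(c)} $j_{1,2,3}-j_{2,1,3}=j_{1,2}-j_{2,1}$ and $j_{1,2,3}-j_{1,3,2}=j_{2,3}-j_{3,2}$.
\end{Prop}

\begin{proof}
(a) In the family over $\fz$, the $A$-fixed locus is a disjoint union of sections $p(\tau)$.
By Proposition~\ref{P:chart}, the spaces $\Phi_{p(\tau)}(\IC)$ form constant sheaves on
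$\fz$. Let $\CF$ be the direct image to $\fz$ of the $!$-restriction of $\IC[-\dim\fz]$ to the
union of the attracting sets. The Bia\l ynicki-Birula filtration makes $\CF$ an iterated
extension of these constant sheaves. So $\CF$ is constant and commutes with base change.

Thus $A$-equivariant localization is a map of constant sheaves
$\CF\otimes\BC(\xi)\to\bigoplus_p\Phi_p\otimes\BC(\xi)$. At $\tau=0$ it is $J_0$. For general
$\tau$ the fibre is affine, the attracting sets are closed, and the map is the tautological
identity. So $J_0$ is the parallel transport to a general fibre. This description does not
involve $\xi$, and by Lemma~\ref{L:can} it is the same for all chambers.

(b) We treat the contraction $\varpi'$; the others are identical. Let
$\CK'=\varpi'_*\IC$, and let $q$ run over the fixed points of its support. Then $J=J'J''$,
where $J''$ maps to $\bigoplus_q\Phi_q(\CK')$ and $J'$ is the sum of the localization maps
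over the points $q$. By \eqref{E:dec}, $J''=\bigoplus1\otimes J^{\nu,\lam_3}$. By
\eqref{E:prod}, $J'=J^{\lam_1,\lam_2}\otimes1$, evaluated at the local weights. The two
descriptions of $\Phi_q(\CK')$ used here agree by Lemma~\ref{L:can}. The local weights have
the same $\hbar$, and the same $\xi$ modulo $\hbar$. Now expand to first order in $\hbar$.

(c) Use the family of \S\ref{SS:fusion}, and the GIT quotient for the wall between the
orderings $123$ and $213$. The argument of \S\ref{SS:fusion} shows that the two orderings
give the same sheaf $\CK'$ on this quotient, and hence the same $J''$. By (a) they also give
the same $J'|_{\hbar=0}$. So $j_{1,2,3}-j_{1,2}$ and $j_{2,1,3}-j_{2,1}$ are both equal to the
first order term of $J''$. The second identity is proved in the same way.
\end{proof}

We identify $\bigotimes\CV^{\lam_i}$ with $\bigoplus M^\Blam_\nu\otimes\CV^\nu$ by means of
$J_0$, and $M_\nu^\Blam$ with $M^\Blam_\nu\otimes v_\nu$.

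\begin{Cor}\label{C:ring}
For dominant $\lam,\eta$ the space $\CU^{\lam,\eta}_{\lam+\eta}$ is a point; in particular $N=0$
for $F_{\lam,\eta}$. The projections $\CV^\lam\otimes\CV^\eta\to\CV^{\lam+\eta}$ define an
associative commutative product with $v_\lam v_\eta=v_{\lam+\eta}$.
\end{Cor}

\begin{proof}
Comparing heights shows that $\dim M^{\lam,\eta}_{\lam+\eta}=1$, and that $F_{\lam,\eta}$ is the
only fixed point. So the projective variety $\varpi^{-1}(0)$ is this smooth point. The stalk
of $\IC$ there is nonzero in degree $0$, so the point is isolated. Dilations contract
everything to $\varpi^{-1}(0)$, whence the first claim.

Associativity follows from Proposition~\ref{P:J}(b). By \eqref{E:prod}, $\varpi$ is an
isomorphism over $\Bun^{\lam+\eta}_\mu$. Fusion commutes with the maps from the constant
sheaf, so it is the identity there. Commutativity now follows from
Proposition~\ref{P:J}(a).
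\end{proof}

\section{The classical $r$-matrix}\label{S:r}

Let $n=2$, let $C\subset S_{\vec k}$ be the exceptional curve, and let $\CL$ be the GIT
polarization of $\fM_\mu(S_{\vec k};V)$.

\begin{Lem}\label{L:chi}
Consider fixed points $p=F_\Bmu\oplus R_1[-1]\oplus R_2[-1]$ labelled by pairs $(\mu_1,\mu_2)$
with sum $\mu$. Assume that $\dim R_i+\frac12|\mu_i|^2$ and the class of $\bar\mu_i$ modulo $G'$
do not depend on $p$. Then, up to a nonzero factor and a term independent of $p$, the weight
of $\CL$ at $p$ is
\[
\chi_p=(\xi,\mu_1)-\tfrac\hbar2(\mu_1,\mu_2).
\]
The Bia\l ynicki-Birula filtration for $\rho$ is given by $\hgt\mu_1$, with the higher values
forming closed subsets.
\end{Lem}

\begin{proof}
By Proposition~\ref{P:ADHM}, $\CL$ is a power of
$\det R\Gamma(E\otimes L(-\linf))\otimes\det R\Gamma(E(-\linf))^{-1}$. Here
$L=\CR_{mk_1}$ has nonzero degree on $C$, and the stabilizers of $s_1,s_2$ act trivially on it.
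Let $L_i$ be its weight at $s_i$. Apply the equivariant Riemann--Roch formula, localized on
the surface. The contributions of $\linf$, of the twisted sectors, and of $\ch_0$ and $\ch_1$ do
not depend on $p$. What remains is
\[
\sum_{i=1,2}L_i\,\frac{\ch_2(E|_{s_i})}{mk_i\eps_1^i\eps_2^i}.
\]
The same sum without the $L_i$ is independent of $p$, since the charge is fixed. Also
$L_1-L_2$ is a nonzero multiple of the tangent weight $\eps_1^1$ of $C$. So it suffices to
compute $\ch_2(E|_{s_1})/t$, where $t=\eps^1_2=k\eps_2/k_1$. By \eqref{E:wts},
\[
\ch_2(E|_{s_1})=\tfrac12|a-\eps_2\bar\mu+t\bar\mu_1|^2-t(\hbar-t)\dim R_1 .
\]
Modulo terms independent of $p$, the quotient is
\[
(a-\eps_2\bar\mu,\bar\mu_1)+\tfrac t2|\bar\mu_1|^2+\tfrac{\hbar-t}2|\mu_1|^2
\equiv(a-\eps_2\mu,\mu_1)+\tfrac\hbar2|\mu_1|^2\equiv\chi_p .
\]
Since $\CL$ is relatively ample, its weights define the filtration. The factor above does not
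depend on $V$, so the direction can be tested on a single bubble. The flow of $\rho$ carries it
along $C$ from $s_1$ to $s_2$, and this adds $m\delta$ to $\mu_1$.
\end{proof}

\subsection{Definition of $r$}
Let $c$ be the class of degree two obtained by normalizing $c_1^\BT(\CL)$ so that its weights
are the $\chi_p$. It acts on $(\CV^{\lam_1}\otimes\CV^{\lam_2})_\mu\otimes\sR$ by an operator
linear in $\xi$ and $\hbar$. On the other hand $J$ diagonalizes it:
\begin{equation}\label{E:c}
c=J^{-1}\chi J=\chi+\hbar[\xi\otimes1,j]+O(\hbar^2).
\end{equation}
For an operator on a tensor product of two factors, a subscript $\beta$ will denote the
component that shifts the two weights by $(\beta,-\beta)$. The map $J$ respects the
Bia\l ynicki-Birula filtration and is constant on the associated graded. So $j_\beta=0$ unless
$\hgt\beta>0$. Let $\Omega_0$ act by $(\mu_1,\mu_2)$. Then
\[
c=\xi\otimes1-\hbar r,\qquad
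r=\tfrac12\Omega_0+\sum_{\hgt\beta>0}r_\beta,\qquad r_\beta=-(\xi,\beta)j_\beta,
\]
and $r$ is independent of the equivariant parameters. Put $\Omega=r_{1,2}+r_{2,1}$.

Apply a fixed matrix coefficient of some $\CV^\eta$ to the second factor of $\Omega_\beta$. This
gives an operator of weight $\beta$ on every $\CV^\lam$. We call such a family of operators a
\emph{leg}, and a \emph{raising leg} if $\hgt\beta>0$.

\begin{Prop}\label{P:r}
Let $x$ be a leg.

\textup{(a)} On $\CV^\lam\otimes\CV^\eta=\bigoplus M^{\lam,\eta}_\nu\otimes\CV^\nu$ we have
$x\otimes1+1\otimes x=\bigoplus1\otimes x$.

\textup{(b)} $[x\otimes1+1\otimes x,\Omega]=0$.

\textup{(c)} $\Omega$ preserves each summand $M^{\lam,\eta}_\nu\otimes\CV^\nu$.
\end{Prop}

\begin{proof}
(a) By Proposition~\ref{P:J}(b) and (c),
\begin{align*}
j_{12,3}-j_{3,12}&=(j_{1,2,3}-j_{1,3,2})+(j_{1,3,2}-j_{3,1,2})\\
&=(j_{2,3}-j_{3,2})+(j_{1,3}-j_{3,1}).
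\end{align*}
Separate the terms that lower the height in the third factor from those that raise it. This
gives $r_{12,3}=r_{1,3}+r_{2,3}$ and $r_{3,12}=r_{3,1}+r_{3,2}$. Now take a matrix coefficient in
the third factor.

(b) Pull back the classes $c$ to $\CU_\mu^{\lam_1,\lam_2,\lam_3}$ along its two partial
contractions. By \S\ref{SS:loc}, Lemma~\ref{L:chi} applies to all the summands in \eqref{E:dec}
at once. So, by the proof of (a), the two classes act by
\[
\xi^{(1)}+\xi^{(2)}-\hbar(r_{1,3}+r_{2,3})\quad\text{and}\quad\xi^{(1)}-\hbar(r_{1,2}+r_{1,3}),
\]
where $\xi^{(i)}$ acts in the $i$-th factor. They commute, and the coefficient of $\hbar^2$ gives
the classical Yang--Baxter equation
\[
[r_{1,2},r_{1,3}]+[r_{1,2},r_{2,3}]+[r_{1,3},r_{2,3}]=0 .
\]
Symmetrizing it in $1,2$ gives $[\Omega_{1,2},r_{1,3}+r_{2,3}]=0$. Symmetrizing it in $2,3$ gives
$[r_{1,2}+r_{1,3},\Omega_{2,3}]=0$. Take matrix coefficients in the third and in the first factor
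respectively.

(c) For $n=2$ the space $\fz$ is a line of weight $\hbar$, and the chambers are those of
$\pm\zeta$. Let $\CK$ be the common direct image of the two total families, and let $i$ be the
embedding of the central fibre. The two polarizations are inverse to each other over
$\tau\ne0$. So the sum of their Chern classes, viewed as a morphism $\CK\to\CK[2]$, factors
through $i_*i^!\CK[2]$. By local acyclicity $i^!\CK[2]=i^*\CK$, and the natural map
$i^!\CK\to i^*\CK$ is multiplication by $\hbar$. On the central fibre the sum is therefore $\hbar$
times an endomorphism of the perverse sheaf $\varpi_*\IC^{\lam,\eta}_\mu$.

On the hyperbolic stalk the sum equals
$\kappa_+(\xi^{(1)}-\hbar r_{1,2})+\kappa_-(\xi^{(2)}-\hbar r_{2,1})$ plus a scalar, where
$\kappa_\pm\ne0$. If there is only one fixed point, $\Omega$ is a scalar. Otherwise setting
$\hbar=0$ gives $\kappa_+=\kappa_-$. In both cases $\Omega$ is induced by an endomorphism of the
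sheaf.
\end{proof}

\section{The dual Lie algebra}\label{S:Lie}

The support condition for $\IC$ enters through the following lemma.

\begin{Lem}\label{L:supp}
Let $u\in M^{\lam,\eta}_\nu$, and let $Y\subset\CU=\CU^{\lam,\eta}_\nu$ be a $\BT$-stable projective
subvariety. Assume that:
\begin{enumerate}
\item a one-parameter subgroup of $\BT$ fixes $Y$ and contracts a neighbourhood onto it;
\item $H^i(Y,\IC)=0$ for $i\ge0$;
\item $u$ lies in an $r$-stable subspace of $(\CV^\lam\otimes\CV^\eta)_\nu$ which is a sum of
subspaces of the $\Phi_p$ with $p\in Y$.
\end{enumerate}
Then $u=0$.
\end{Lem}

\begin{proof}
The vector $u$ belongs to the skyscraper summand of $\varpi_*\IC$, so it is a compactly supported
class in $H^0_{\BT,c}(\CU,\IC)$. The subspace in (3) is stable under $c$, with eigenvalues $\chi_p$
for $p\in Y$. The $\chi_p$ are distinct for distinct fixed points. So the localization of $u$
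vanishes at the fixed points outside $Y$. Hence the pairing $\langle u,y\rangle$ with
$y\in H^*_\BT(\CU,\IC)$ depends only on $y|_Y$.

The attracting set $O$ of $Y$ is open by (1), and $H^*(O,\IC)=H^*(Y,\IC)$ is pure. The group
$H^{i+1}_{\CU\setminus O}(\CU,\IC)$ has weights $\ge i+1$, so $H^i(\CU,\IC)\to H^i(O,\IC)$ is onto.
Both spaces are equivariantly formal. By (2), the $\sR$-module $H^*_\BT(Y,\IC)$ is therefore
generated by the restrictions of classes $y$ of negative degree. For these,
$\langle u,y\rangle\in\sR$ has negative degree and vanishes. So $u$ pairs to zero with every class.
The pairing is nondegenerate on the skyscraper summand, and hence $u=0$.
\end{proof}

The \emph{depth} of a vector in $\CV^\lam_\mu$ is $\hgt(\lam-\mu)$. A vector is \emph{primitive} if
all raising legs kill it.

\begin{Lem}\label{L:prim}
Let $v\in\CV^\lam_\mu$ be primitive of depth $d>0$, with $\mu$ dominant. Assume that no $\CV^\nu$
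contains a nonzero primitive vector of depth strictly between $0$ and $d$. Then $v=0$.
\end{Lem}

\begin{proof}
Put $\beta=\lam-\mu$. By Lemma~\ref{L:wt}(a), $2(\lam,\beta)>|\beta|^2\geq0$. The product
$vv_\lam\in\CV^{2\lam}$ is primitive by Proposition~\ref{P:r}(a). Consider
\[
u=v\otimes v_{2\lam}-v_\lam\otimes vv_\lam\in\CV^\lam\otimes\CV^{2\lam}.
\]
Its components in the spaces $M_\nu\otimes\CV^\nu$ are primitive of depth at most $d$. By
assumption they vanish unless $\nu=3\lam$ or $\nu=3\lam-\beta$. The component for $3\lam$ vanishes by
Corollary~\ref{C:ring}. Thus $u\in M_{3\lam-\beta}$.

The two terms of $u$ are eigenvectors of $\Omega$, with the distinct eigenvalues
$(\lam-\beta,2\lam)$ and $(\lam,2\lam-\beta)$. By Proposition~\ref{P:r}(c),
$v\otimes v_{2\lam}\in M_{3\lam-\beta}$. This vector spans an $r$-stable line in $\Phi_p$, where
$p=(\mu,2\lam)$. By Corollary~\ref{C:ring}, the local model at $p$ is the cone $\CU^\lam_\mu$, which
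has positive dimension. By \eqref{E:wts} its dilations come from a subgroup of $\BT$. So
Lemma~\ref{L:supp} applies with $Y=\{p\}$.
\end{proof}

\begin{Prop}\label{P:action}
There are legs $e_i,f_i$ of weights $\pm\alpha_i$ which, together with the grading, make every
$\CV^\lam$ a direct sum of integrable highest weight $\gd$-modules.
\end{Prop}

\begin{proof}
Choose $\lam$ with $\lam-\alpha_i$ dominant. Then $\CV^\lam_{\lam-\alpha_i}\ne0$ by
Lemmas~\ref{L:wt}(c) and~\ref{L:Phi}. If all legs of weight $\alpha_i$ were zero, this space would
consist of primitive vectors of depth $1$, contrary to Lemma~\ref{L:prim}. So there is a nonzero leg
$e_i$ of weight $\alpha_i$. Proposition~\ref{P:r}(b) gives
\[
[e_i\otimes1,\Omega_{-\alpha_j}]=-[1\otimes e_i,\Omega_{\alpha_i-\alpha_j}].
\]
For $j\ne i$ the right side vanishes, because $\alpha_i-\alpha_j$ is nonzero of height $0$. For $j=i$
it equals $(\alpha_i,\cdot)\otimes e_i$. Apply a matrix coefficient that does not vanish on $e_i$, and
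rescale. We get legs $f_i$ with $[e_i,f_j]=\delta_{ij}\check\alpha_i$.

These operators are locally nilpotent by Lemma~\ref{L:wt}(a). The representation theory of
$\mathfrak{sl}_2$ now gives the following fact, and its mirror image:
\begin{quote}
$(*)$ A nonzero operator of weight $\beta$ commuting with $f_i$ has $\check\alpha_i(\beta)\le0$. If
$\check\alpha_i(\beta)=0$, it also commutes with $e_i$.
\end{quote}
Applied to $(\operatorname{ad}e_i)^{1-\check\alpha_i(\alpha_j)}e_j$ and to its counterpart for the
$f$'s, this yields the Serre relations. So $\gd$ acts, by \cite[Theorem~9.11]{Kac}. The heights of
the weights are bounded above, and complete reducibility follows from \cite[Theorem~10.7]{Kac}.
\end{proof}

Let $\Omega^{\mathrm{alg}}$ be the Casimir tensor of $\gd$ for the invariant form extending
$(\cdot,\cdot)$. Put $D=\Omega-\Omega^{\mathrm{alg}}$.

\begin{Lem}\label{L:D}
Each $D_\beta$ commutes with the $e_i$ and $f_i$ acting in either tensor factor, and $D_\beta=0$ unless
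$\beta\in\BQ\delta\setminus\{0\}$.
\end{Lem}

\begin{proof}
We have $D_\beta=0$ if $\hgt\beta=0$. By symmetry it suffices to use induction on $\hgt\beta>0$. Since
$D$ commutes with the diagonal action,
\[
[f_i\otimes1,D_\beta]=-[1\otimes f_i,D_{\beta-\alpha_i}],\qquad
[1\otimes e_i,D_\beta]=-[e_i\otimes1,D_{\beta-\alpha_i}].
\]
The right sides vanish by induction. If $D_\beta\ne0$, then $(*)$ gives $\check\alpha_i(\beta)\le0$ for
all $i$. As $\beta$ has level $0$, all these numbers vanish, so $\beta\in\BQ\delta$. The second half of
$(*)$ gives the remaining commutation relations.
\end{proof}

\subsection{Proof of Theorem~\ref{T:B}}
(a) A primitive vector is killed by the $e_i$, so its weight is dominant. By Lemma~\ref{L:prim} and
induction on the depth, there are no nonzero primitive vectors of positive depth.

Call a vector \emph{singular} if all $e_i$ kill it. Suppose that some $\CV^\lam$ is reducible. Choose
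$\lam$ and a nonzero singular vector $v\in\CV^\lam_{\lam-\beta}$ of the least possible positive depth.
Some raising leg does not kill $v$. The raising legs of $\Omega^{\mathrm{alg}}$ do kill it, so some
raising leg of $D$ does not. By Lemma~\ref{L:D} this leg takes $v$ to a singular vector of smaller
depth, that is, to a multiple of $v_\lam$. Hence $\beta\in\BQ\delta$.

Let $P\subset(\CV^\lam\otimes\CV^\lam)_{2\lam-\beta}$ be the space of vectors singular in both factors.
It is stable under $r$ by Lemma~\ref{L:D}. By minimality it involves only the fixed points
$(\lam-\beta,\lam)$ and $(\lam,\lam-\beta)$. Put
\[
u=v\otimes v_\lam-v_\lam\otimes v\in P .
\]
The components of $u$ in the $M_\nu\otimes\CV^\nu$ are singular, and the one for $\nu=2\lam$ vanishes by
Corollary~\ref{C:ring}. By minimality again, $u\in M_{2\lam-\beta}$.

Let $Y\subset\CU^{\lam,\lam}_{2\lam-\beta}$ consist of the points whose bundle is $F_{\lam,\lam}$ and whose
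bubbles all lie on $C$. It contains both fixed points, since $\bar\beta=0$. It is projective, being
closed in a finite union of images of symmetric powers of $C$. We check the first two conditions of
Lemma~\ref{L:supp}.

By \eqref{E:wts}, the subgroup $\{\eps_1=\eps_2,\ a=0\}$ fixes $C$, acts trivially on $F_{\lam,\lam}|_C$,
and contracts the normal direction. In a chart at a point of $Y$ we have $N=0$, by
Corollary~\ref{C:ring}. Up to gauge and the order of the coordinates, the subgroup acts on the local
ADHM data by $(B_1,B_2,i,j)\mapsto(B_1,tB_2,i,tj)$. The limit at $t=0$ is the flat bundle with bubbles
on the fixed axis. This proves (1).

A stratum meeting $Y$ has dimension $2l$, where $l$ is the number of its moving bubbles, and it meets
$Y$ in dimension at most $l$. It is not open, so $\IC$ lies in degrees $<-2l$ along it. This proves
(2).

So $u=0$, which is absurd. Therefore $\CV^\lam\simeq L(\lam)$.

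(b) By Propositions~\ref{P:r}(a) and~\ref{P:J}(b), the isomorphism
$J_0:\bigoplus M^\Blam_\nu\otimes\CV^\nu\to\bigotimes\CV^{\lam_i}$ is $\gd$-linear. The $\CV^\nu$ are
irreducible and pairwise non-isomorphic. So $J_0$ identifies $M^\Blam_\nu$ with
$\Hom_{\gd}(\CV^\nu,\bigotimes\CV^{\lam_i})$, and we apply \eqref{E:dec}.

(c) By Lemma~\ref{L:Phi}, $\Phi$ is faithful on the semisimple perverse sheaves in question. So both
compatibilities can be checked after applying $\Phi$, where they are Proposition~\ref{P:J}(a) and (b).

(d) Each $D_\beta$ raises the height in one factor, so it kills $v_\lam\otimes v_\eta$. By (a) and
Lemma~\ref{L:D}, $D=0$. Thus $r=\frac12\Omega_0+\sum_{\hgt\beta>0}\Omega^{\mathrm{alg}}_\beta$ is the
standard $r$-matrix. \qed

\end{document}
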